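\documentclass[11pt,letterpaper]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumitem,hyperref}

\newtheorem{introtheorem}{Theorem}
\newtheorem{introcorollary}[introtheorem]{Corollary}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{question}[theorem]{Question}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\DeclareMathOperator{\asdim}{asdim}
\newcommand{\asdimAN}{\operatorname{asdim}_{\mathrm{AN}}}

\title{Asymptotic dimension of finitely generated small cancellation groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We show that a finitely generated group with a $C(6)$, $C(4)$--$T(4)$ or $C(3)$--$T(6)$ presentation, finite or infinite, has asymptotic dimension exactly 2 unless it is virtually free. For finite presentations the same holds for Assouad--Nagata dimension. Sledd bounded the Assouad--Nagata dimension of all finitely generated $C'(1/6)$ groups by 2. We show that his constant is optimal: for every $\lambda>1/6$, some finitely generated $C'(\lambda)$ group has infinite Assouad--Nagata dimension.
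\end{abstract}

\section{Introduction}

Gromov's asymptotic dimension ($\asdim$) counts the colors needed to break a metric space, at any prescribed scale, into bounded monochromatic clusters \cite{Gromov}. If the size of the clusters must be linear in the scale, one obtains the asymptotic Assouad--Nagata dimension ($\asdimAN$). Sledd \cite{Sledd} proved that $\asdimAN(G)\le2$, and so $\asdim(G)\le 2$, for every finitely generated $C'(1/6)$ group $G$, with no restriction on the number of relators.

Our main result extends the bound on asymptotic dimension to all three classical small cancellation conditions, and says when it is attained.

\begin{introtheorem}\label{main}
Let $G=\langle S\mid R\rangle$, where $S$ is finite and $R$ satisfies $C(6)$, $C(4)$--$T(4)$ or $C(3)$--$T(6)$.
\begin{enumerate}[label=\normalfont(\alph*)]
\item $\asdim(G)\le2$.
\item $\asdim(G)=2$ if and only if $G$ is not virtually free. This is always the case when $R$ is infinite.
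\item If $R$ is finite, then $\asdimAN(G)\le2$.
\end{enumerate}
\end{introtheorem}

In particular, all of these groups have property A \cite{HR}. Together with Sledd's theorem, part (b) answers the question that closes \cite{Sledd}.

\begin{introcorollary}
Every finitely generated, infinitely presented $C'(1/6)$ group $G$ has $\asdim(G)=\asdimAN(G)=2$.
\end{introcorollary}

One would like to replace $\asdim$ by $\asdimAN$ in part (a). This turns out to be impossible.

\begin{introtheorem}\label{examples}
For every $\lambda>1/6$ there is a finitely generated $C'(\lambda)$ group $G$ with $\asdim(G)=2$ and $\asdimAN(G)=\infty$. For every $m\ge6$ there is also such a $C(m)$ group.
\end{introtheorem}

Recall that $C'(1/5)$ implies $C(6)$, while for $\lambda>1/5$ the condition $C'(\lambda)$ gives no bound on dimension (Remark \ref{golberg}). The suprema of the two dimensions over finitely generated $C'(\lambda)$ groups are therefore known for every $\lambda$:
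\[
\begin{array}{c|ccc}
 & 0<\lambda\le 1/6 & 1/6<\lambda\le1/5 & \lambda>1/5\\ \hline
\asdim & 2&2&\infty\\
\asdimAN & 2&\infty&\infty
\end{array}
\]

Apart from \cite{Sledd}, the closest earlier work is that of Blufstein, Chepoi, Gui and Osajda \cite{BCGO}. They bound the Assouad--Nagata dimension of classical $C(3)$--$T(6)$ groups by 338, and that of finitely generated graphical ones by 676. They conjecture the bound 2, and they record that finiteness of asymptotic dimension is open even for finitely presented small cancellation groups. Theorem \ref{main} settles both points for classical presentations on finitely many generators. The same authors proved property A for finitely presented $C(6)$ groups \cite{Fit}. Wright \cite{Wright} obtained bounds on $\asdim$, depending on relator length, for finite $B(6)$ and $B(4)$--$T(4)$ presentations. The first groups with $\asdim<\asdimAN=\infty$ are due to Nowak \cite{Nowak}.

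From \cite{Sledd} we borrow the plan of showing that annuli are one-dimensional and then applying the Hurewicz theorem. The tight geodesics used there are not available here, since our groups may contain flats and their relators may be badly distorted. Instead we map each annulus to a graph so that long paths become homotopic to much shorter ones. Flats are handled by a height function on the flat part of each sphere. Long relators are handled by removing the layers of an annulus one at a time, at a cost that does not depend on the length of the paths considered.

Section \ref{prelim} gives a criterion for coloring a space by means of a map to a graph. Section \ref{towers} studies certain inverse sequences of graphs, and Section \ref{layers} extracts such a sequence from a small cancellation presentation. Theorem \ref{main} is proved in Section \ref{proof}, and Theorem \ref{examples} in Section \ref{sharp}.

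\section{Preliminaries on asymptotic dimension and maps to graphs}\label{prelim}

An \emph{$r$-chain} in a metric space $X$ is a finite sequence whose consecutive terms are at distance at most $r$. We have $\asdim(X)\le n$ if for every $r$ there are a number $D(r)$ and a coloring of $X$ with $n+1$ colors in which all monochromatic $r$-chains have diameter at most $D(r)$. We have $\asdimAN(X)\le n$ if one can take $D(r)=ar+b$. See \cite{BDLM} for equivalent definitions. An \emph{$(r,D)$-coloring} will always mean a coloring with \emph{two} colors whose monochromatic $r$-chains have diameter at most $D$.

We use the following case of the Hurewicz mapping theorems.

\begin{theorem}[\cite{BDLM}]\label{hurewicz}
Let $h:X\to\mathbb N$ be Lipschitz. Suppose that for all integers $r,k\ge1$ there is $D(r,k)$ such that every set $h^{-1}([n,n+k])$ has an $(r,D(r,k))$-coloring. Then $\asdim(X)\le2$. If $D(r,k)=O(r+k)$, then $\asdimAN(X)\le2$.
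\end{theorem}

Edges of graphs have length one, $d$ is the path metric, and paths are edge paths. The length of a path $\alpha$ is $\ell(\alpha)$. Its \emph{reduction} is obtained by cancelling backtracks, and $\|\alpha\|$ is the length of the reduction. Homotopies of paths fix endpoints. A \emph{map of graphs} $g:A\to Q$ sends vertices to vertices and edges to paths, possibly trivial. The \emph{support} of a vertex or edge $c$ of $Q$ is the set of vertices $x\in A$ such that $c$ lies on the image of a path of length at most one starting at $x$.

The next lemma is a variant of the usual Lipschitz approximation argument for maps to trees.

\begin{lemma}\label{smoothing}
Let $A$ be locally finite, $g:A\to Q$ a map of graphs, $t\ge1$ an integer and $m>0$. Suppose that $\|g\alpha\|\le m$ whenever $\ell(\alpha)\le t$. Then there is a map $F$ from the vertices of $A$ to the points of $Q$ such that $d(Fx,Fy)\le 2m/t$ for adjacent $x,y$, and each $Fx$ lies on the image of a path of length at most $t$ starting at $x$.
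\end{lemma}

\begin{proof}
We may assume that $A$ and $Q$ are connected. Lift $g$ to a map $\tilde g:\tilde A\to\tilde Q$ of universal covers. Call a function $z\mapsto d(z,c)+a$ on the tree $\tilde Q$ a \emph{cone} with center $c$. The maximum of two cones is a cone whose center lies between their centers. If two cones differ by at most $\eta$ everywhere, then their centers are at most $\eta$ apart, as one sees by evaluating at both centers.

Put $\eta=2m/t$, and for a vertex $x\in\tilde A$ let
\[
u_x(z)=\sup_y\big(d(z,\tilde gy)-\eta\, d(x,y)\big),
\]
where $y$ runs over the vertices of $\tilde A$. If $d(x,y)\ge t$, then $d(\tilde gx,\tilde gy)\le m\lceil d(x,y)/t\rceil\le\eta\, d(x,y)$, so the term of $y$ is at most the term of $x$. Hence $u_x$ is a maximum of finitely many cones. It is thus a cone, and its center $\tilde Fx$ lies in the convex hull of the points $\tilde gy$ with $d(x,y)\le t$. For adjacent $x,y$ we have $|u_x-u_y|\le\eta$. The map $\tilde F$ is equivariant, so it descends to the required map.
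\end{proof}

\begin{proposition}\label{criterion}
Let $A$ be a subgraph of a connected, locally finite graph $\Gamma$. Let $B$ be a set of vertices such that $A$ contains every path of length at most $r$ starting in $B$. Let $g:A\to Q$ satisfy $\|g\alpha\|\le t/(10r)$ whenever $\ell(\alpha)\le t$. Suppose that, in the metric of $\Gamma$,
\begin{enumerate}[label=\normalfont(\roman*)]
\item the $t$-neighborhood of the support of each edge of $Q$ has diameter at most $D$;
\item the $t$-neighborhood of the support of each vertex of $Q$ has a $(D+2r,D')$-coloring.
\end{enumerate}
Then $B$ has an $(r,D'+2D+2r)$-coloring.
\end{proposition}

\begin{proof}
Take $F$ from Lemma \ref{smoothing}. Points of $B$ at distance at most $r$ have images at distance at most $1/5$. For an edge $e$ of $Q$, let $U_e\subseteq B$ be the preimage under $F$ of the closed middle half of $e$. For a vertex $v$, let $V_v\subseteq B$ be the preimage of the open ball of radius $1/4$ about $v$. These sets partition $B$, and they lie in the $t$-neighborhoods of the corresponding supports. Color each $V_v$ using (ii). Split each edge $e$ at its midpoint into two disjoint halves, and give $U_e$ one color over each half.

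If a step of an $r$-chain passes from one half of an edge $e$ to the other, then both of its points are in $U_e$, and they have different colors. So a monochromatic $r$-chain meets at most one set $V_v$. Each stretch of the chain outside $V_v$ stays in a single $U_e$. The points of the chain in $V_v$ therefore form a monochromatic $(D+2r)$-chain, and the bound follows.
\end{proof}

\section{Towers of graphs}\label{towers}

A \emph{turn} in a graph is a reduced path of length two. The reverse of an oriented edge $e$ is $\bar e$.

\begin{definition}
A \emph{tower} consists of graphs $\Sigma_0,\Sigma_1,\dots$, where $\Sigma_0$ is a point, maps of graphs $p:\Sigma_{n+1}\to\Sigma_n$ sending each edge to an edge or a vertex, and a set of turns, closed under reversal, which we call \emph{straight}. A path is \emph{straight} if all its subpaths of length two are straight turns. We require the following.
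\begin{enumerate}[label=(S\arabic*)]
\item A turn that $p$ maps to a turn is straight.
\item If $e_1e_2e_3e_4$ is straight, then $p(e_2)p(e_3)$ is a straight turn.
\end{enumerate}
\end{definition}

Fix a tower. An oriented edge is \emph{extendable} if it is the first edge of a straight path of length three. An edge is \emph{flat} if both its orientations are extendable, and a path is \emph{flat} if all its edges are. Thus every edge of a straight path is flat, except possibly the first two and the last two. By (S2), $p$ maps flat edges to edges. For a flat path $ee'$ we have:
\begin{enumerate}[label=(F\arabic*)]
\item If $ee'$ is straight, then $p(e)p(e')$ is straight and $p(e)$ is extendable.
\item If $ee'$ is not straight, then $p(e')=p(\bar e)$.
\end{enumerate}
For (F1), extend $ee'$ by two edges at each end and apply (S2). Statement (F2) follows from (S1).

\begin{lemma}\label{height}
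There is an integer-valued function $\theta$ on the vertices of the tower with these properties.
\begin{enumerate}[label=\normalfont(\alph*)]
\item The values of $\theta$ at the ends of a flat edge differ by exactly one.
\item Along a straight flat path, a rise of $\theta$ is never followed by a fall.
\item Let $n\ge1$ and $L\ge2$, and let $u,v\in\Sigma_n$ be joined by a flat path on which $\theta$ takes at most $L$ values. Then there are vertices $u',v'$, equal or adjacent to $u,v$ respectively, such that $p(u'),p(v')$ are joined by a flat path on which $\theta$ takes at most $L-1$ values.
\end{enumerate}
\end{lemma}

\begin{proof}
Put $\theta=0$ on $\Sigma_0$, and suppose that $\theta$ is defined on $\Sigma_{n-1}$. For each non-flat edge of $\Sigma_{n-1}$ choose one orientation that is not extendable. Call $v\in\Sigma_n$ a \emph{tip} if some flat edge $e$ ends at $v$ and $p(e)$ is one of the chosen oriented edges. In this case (F1) and (F2) show that all flat edges ending at $v$ have the same image, and that there is no straight flat turn at $v$. Let $\theta(v)$ be one more than the value of $\theta$ at the initial vertex of $p(e)$. If $v$ is not a tip, put $\theta(v)=\theta(p(v))$.

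Let $e$ be flat. If $p(e)$ is flat, then neither end of $e$ is a tip. Otherwise exactly one end is a tip, and $\theta$ is larger by one at that end. This proves (a). Suppose that $\theta$ rises and then falls along a straight flat turn. Its middle vertex is not a tip, so both its edges have flat images. By (F1), the image of the turn contradicts (b) in $\Sigma_{n-1}$. This proves (b).

For (c) we may assume that the path is nontrivial. Consider those of its vertices that are tips or at which $\theta$ attains its maximum on the path. Each is higher than its neighbors on the path, so no two are consecutive. If such a vertex is interior to the path, then the images of the two adjacent edges cancel, by (b) and (F2). Delete all these vertices and their adjacent edges. The images of the remaining parts fit together into a flat path on which $\theta$ takes at most $L-1$ values.
\end{proof}

For an integer $K\ge1$, a \emph{$K$-marker} is a flat edge at whose higher end $\theta$ is divisible by $K$. Let $\pi:\Sigma_n\to\Sigma_n/K$ contract all flat edges other than $K$-markers. Two vertices with the same image are joined by a flat path on which $\theta$ takes at most $K$ values.

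\begin{proposition}\label{shortening}
Every path $\gamma$ in $\Sigma_{n+K}$ satisfies $\|\pi p^K\gamma\|\le 17\,\ell(\gamma)/K+8$.
\end{proposition}

\begin{proof}
Call a path \emph{almost straight} if it has the form $a\beta b$, where $\beta$ is straight and $\ell(a),\ell(b)\le1$. We claim that its image under $p$ is homotopic to an almost straight path of no greater length. This is clear for paths of length at most three. Otherwise take $\beta=e_1\cdots e_s$ as long as possible. By (S1), $\|p(ae_1)\|\le1$ and $\|p(e_sb)\|\le1$. By (S2), $p(e_2\cdots e_{s-1})$ is straight. This proves the claim.

Let $\gamma_i$ be the reduction of $p^i\gamma$, and let $b_i$ be its number of non-straight turns. At each such turn, $p$ collapses an edge or creates a backtrack. Hence $\ell(\gamma_i)-\ell(\gamma_{i+1})\ge b_i/2$, and $b_i\le2\ell(\gamma)/K$ for some $i<K$. Cut this $\gamma_i$ into $b_i+1$ straight paths. By the claim, $p^K\gamma$ is homotopic to a concatenation of at most $2\ell(\gamma)/K+1$ almost straight paths, of total length at most $\ell(\gamma)$.

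Apart from three edges at each end, an almost straight path of length $s$ is straight and flat. By Lemma \ref{height}(b), this middle part contains at most $s/K+2$ markers. So at most $s/K+8$ edges survive under $\pi$. Summing gives the result.
\end{proof}

\section{The layers of a small cancellation group}\label{layers}

\subsection{The conditions $C(m)$ and $T(q)$}\label{conditions}

Our conventions follow \cite[Chapter V]{LS}. The set $R$ consists of nonempty cyclically reduced words and is closed under cyclic shifts and inversion. A \emph{piece} is a nonempty common prefix of two distinct elements of $R$, or a path with such a label. Inverses and nonempty subwords of pieces are pieces. The condition $C(m)$ says that no element of $R$ is a product of fewer than $m$ pieces. The condition $C'(\lambda)$ says that a piece which is a prefix of $w\in R$ is shorter than $\lambda|w|$. The \emph{star graph} has vertex set $S^{\pm1}$ and an edge for each pair $\{w,w^{-1}\}\subseteq R$, joining the first letters of $w$ and $w^{-1}$. The condition $T(q)$ says that it has no cyclically reduced closed path of length $h$ with $3\le h<q$.

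Suppose that $s\in S$ is not a piece. Then either $s$ occurs in no relator, or up to shifts and inversion it occurs in just one, of the form $(su)^j$ with $u$ not involving $s$. Deleting $s$ and this relator removes a cyclic free factor from $G$ and preserves $C(m)$ and $T(q)$. For either of our dimensions, that of a free product is at most the maximum of 1 and the dimensions of the factors \cite{BDK,BH}. Since $S$ is finite, it is enough to prove our dimension bounds when \emph{every letter is a piece}. We assume this until the end of Section \ref{proof}.

\subsection{Construction of the layers}

In this subsection and the next, we fix one of the hypotheses $C(6)$ and $C(4)$--$T(4)$, and $\Gamma$ is the Cayley graph of $G$. A \emph{cell} is a closed path labeled by an element of $R$, up to change of base point and direction. A nontrivial path common to two distinct cells is a piece.

We build $\Gamma$ by coset enumeration, using Stallings folds \cite{Stallings}. The outcome is related to the known descriptions of these complexes by systolic and quadric geometry \cite{OP,Hoda}.

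\begin{proposition}\label{structure}
The graph $\Gamma$ is a union of subgraphs $\{1\}=\Gamma_0\subseteq\Gamma_1\subseteq\cdots$ with the following properties. Here $Y_0=\Gamma_0$, and for $n\ge1$ the \emph{layer} $Y_n$ is the subgraph of $\Gamma_n$ spanned by the vertices outside $\Gamma_{n-1}$.
\begin{enumerate}[label=\normalfont(\alph*)]
\item To obtain $\Gamma_n$ from $\Gamma_{n-1}$, one first adds disjoint \emph{trees}, each joined by a single edge, its \emph{stem}, to a vertex of $Y_{n-1}$, its \emph{root}. One then adds nontrivial \emph{arcs} with disjoint interiors, each joining two different trees.
\item Each arc of $Y_n$ lies on a cell, said to have \emph{level} $n$. This cell consists of the arc, two \emph{sides} that descend through the trees and stems to the roots, and a \emph{base}, which is an embedded, possibly trivial path in $Y_{n-1}$. All cells arise in this way.
\item Sides are pieces, and every tree edge and stem lies on a side.
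\item Call a turn at a tree vertex a \emph{valley} if it does not use the edge leading toward the root. Under $C(6)$, no base contains an arc. Under $C(4)$--$T(4)$, no base contains a valley.
\end{enumerate}
\end{proposition}

We first note some consequences, which are also used inductively in the proof. A nontrivial reduced path in $Y_n$ without valleys lies on a cell of level $n$. A reduced path in $Y_n$ that contains no arc has at most one valley. Hence \emph{a base without a valley is trivial or a piece, and a valley divides a base into two pieces}. Under $C(6)$ it follows that \emph{no arc is a piece}.

\begin{proof}
We construct the $\Gamma_n$ as abstract labeled graphs. They will be \emph{folded}: distinct edges leaving a vertex have distinct labels. For the moment, a cell means one of the cycles we have attached. We also arrange that, at each vertex of $\Gamma_{n-1}$, each element of $R$ is read around a cell of $\Gamma_n$.

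Suppose that $\Gamma_n$ is built. Take a vertex $v\in Y_n$ and a word $w\in R$ that is not read around a cell at $v$. Let $B$ be the maximal path in $\Gamma_n$, a priori infinite, which reads part of $\cdots www\cdots$ with a copy of $w$ starting at $v$. At no vertex of $B$ is the corresponding shift of $w$ read around a cell, since $B$ would then wind around that cell. Thus $B\subseteq Y_n$, and any nontrivial path that $B$ shares with a cell is a piece.

Under $C(6)$ it follows that $B$ contains no arc. Under $T(4)$ it contains no valley. Indeed, each edge of a valley is consecutive on some cell with the edge leading toward the root, so a valley in $B$ would give a triangle in the star graph. In both cases $B$ is embedded. It consists of at most two pieces under $C(6)$, and at most one under $C(4)$--$T(4)$. In particular it is shorter than $w$.

Complete $B$ to a cycle labeled $w$ by attaching a new path, an \emph{ear}. Do this for all pairs $(v,w)$, using the same ear for pairs that differ by sliding along $B$ or by reversal. An end of an ear determines a vertex $x$ and a word $w'\in R$, read around the cycle from $x$ into the ear. Conversely, $(x,w')$ determines that end. Its \emph{side} is given by the longest prefix of $w'$ shared with the word of another ear end at $x$, or by the first letter of $w'$ if nothing is shared. Sides are pieces. The base $B$ and the two sides amount to at most four pieces under $C(6)$ and three under $C(4)$--$T(4)$, so they leave a nontrivial arc of the cycle uncovered.

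Now identify initial segments of sides that have the same starting point and label. This produces the trees and stems of $\Gamma_{n+1}$. The graph is folded, by the maximality of the bases and sides. The two sides of a cell lie in different trees: either their roots differ, or their first letters differ because $w$ is cyclically reduced. This completes the induction.

The union of the $\Gamma_n$ is connected and folded, and every element of $R$ labels a closed path at every vertex. Every letter occurs in $R$, so the union covers the rose on $S$. Deleting one edge from each arc leaves a spanning tree. By induction on the level, the cells therefore normally generate the fundamental group. So the union is the Cayley graph.
\end{proof}

Choose in each arc an edge as near as possible to its middle, and call it the \emph{bridge} of the cell.

\subsection{The tower of spheres}

Under $C(6)$, mark the first and last edge of every arc. These are distinct, since letters are pieces. Under $C(4)$--$T(4)$, mark the bridges. Let $\sigma:Y_n\to\Sigma_n$ contract all unmarked edges. Each tree becomes a vertex, and we let $p$ send this vertex to the $\sigma$-image of the root. For each cell, $p$ will map the $\sigma$-image of the arc onto the $\sigma$-image of the base.

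\emph{Under $C(4)$--$T(4)$}, this determines $p$, since a base contains at most one bridge. The edges of $\Sigma_n$ correspond to the cells of level $n$. A turn formed by two cells is declared straight if neither of their bases, read from the common root, is an initial segment of the other.

\emph{Under $C(6)$}, a cell gives two edges of $\Sigma_n$, meeting at a \emph{middle vertex}. If its base meets a tree, then that tree is unique, and $p$ sends the middle vertex to it. Otherwise the $\sigma$-image of the base is a point, and both edges are collapsed. The turn at a middle vertex is declared straight if the base has a valley. A turn at a tree vertex is declared straight if $p$ maps it to a turn. Equivalently, the root is interior to an arc, and the two bases run from it in opposite directions and cover that arc.

\begin{lemma}
In both cases these data form a tower.
\end{lemma}

\begin{proof}
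\emph{The case $C(6)$.} A base containing two marked edges has a valley, which gives (S1). Let $e_1e_2e_3e_4$ be straight. Suppose first that $e_2$ and $e_3$ meet at a tree vertex. Then $p(e_2)p(e_3)$ is the turn at the middle vertex of a cell $P$ whose arc is covered by two pieces. With the sides this makes four pieces. By $C(6)$ the base of $P$ has a valley, as required.

Suppose instead that $e_2$ and $e_3$ come from one cell. Its base runs from inside the arc of a cell $P$, through a valley at a vertex $u$, into the arc of a cell $P'$. Since $e_1e_2$ is straight, the part of $P$ from $u$ to the far end of its arc is covered by two pieces. The path from $u$ down to the root $v$ is a piece, and so is the other side of $P$. Hence the base of $P$ has a valley. The same holds for $P'$.

Read these two bases from $v$. Before reaching its valley, each can only run to the end of the arc containing $v$, if there is one, and descend in a tree. If they began with the same edge, they would therefore agree up to the first of the two valleys, say that of $P$. The path from $u$ through $v$ to this valley would be a single piece, and $P$ would be a product of five pieces. So the bases begin with different edges. Then $v$ is interior to an arc which the bases cover, and $p(e_2)p(e_3)$ is straight.

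\emph{The case $C(4)$--$T(4)$.} If one base is an initial segment of another and both contain a bridge, they cross the same bridge in the same direction. This gives (S1).

At a straight turn the two bases separate at some vertex. The two edges by which they leave it form a valley. Otherwise these edges would be consecutive on a cell, and together with the preceding common edge (possibly the stem) they would violate $T(4)$.

Let $C_1C_2C_3C_4$ be straight, and let the bases of $C_i$ and $C_{i+1}$ separate at $u_i$. The base of $C_2$ ascends from $u_1$, descends into $u_2$, and has no valley. So between these vertices it crosses the whole arc of a cell $P=p(C_2)$. Likewise the base of $C_3$ crosses the arc of $P'=p(C_3)$ between $u_2$ and $u_3$. The cells $P$ and $P'$ part at $u_2$, so they form a turn. Suppose that the base of $P$ is an initial segment of that of $P'$. Then $P$ is covered by three pieces: the path from $u_1$ to $u_2$, the path from $u_2$ down to the root and along the base, and the side through $u_1$. This contradicts $C(4)$. By symmetry, the turn $PP'$ is straight.
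\end{proof}

Let $\delta\le d$ be the path metric in which two vertices of $\Gamma$ are adjacent if they lie on a common cell. It is $G$-invariant, and the $\delta$-ball of radius $n$ about $1$ lies in $\Gamma_n$. The construction gives the following.
\begin{enumerate}[label=(P\arabic*)]
\item Every edge of $\Gamma$ lies in a layer, or joins some $x\in Y_n$ to some $y\in Y_{n-1}$ with $\sigma(y)=p\sigma(x)$.
\item For a vertex $v\in\Sigma_n$, the set $\sigma^{-1}(v)$ has $\delta$-diameter at most 2. If $n\ge1$, it is at $\delta$-distance at most 1 from $\sigma^{-1}(p(v))$.
\end{enumerate}

\subsection{The case $C(3)$--$T(6)$}

Here the star graph has no loops. It has no double edges either, since going twice around one would violate $T(6)$. So it has girth at least 6, and $R$ is finite. Fill each cell of the Cayley graph with a polygon, and triangulate the polygons by diagonals. The resulting complex $X$ is simply connected, locally finite and quasi-isometric to $G$, and its vertex links have girth at least 6. With equilateral triangles it is CAT(0), hence simplicial, and it is systolic of dimension at most two.

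Fix a base vertex, and call the subgraph spanned by the vertices at combinatorial distance $n$ the $n$th sphere. We use the projection lemma \cite[Section 7]{JS}: given a simplex in the $n$th sphere, $n\ge1$, the vertices of the $(n-1)$st sphere adjacent to all its vertices span a nonempty simplex, its \emph{projection}. Since $X$ is flag and has no 3-simplices, an edge projects to a vertex, and a vertex projects to a vertex or an edge.

Let $\Sigma_n$ be the barycentric subdivision of the $n$th sphere. Let $p$ send the barycenter of a simplex to the barycenter of its projection. Call a turn straight if $p$ maps it to a turn, so that (S1) holds.

To check (S2), suppose that $p$ is injective on a subdivided edge $xy$ with projection $v$. Then $x$ and $y$ project to distinct edges $vu$ and $vu'$. The link of $v$ contains the path $u,x,y,u'$ and has no 5-cycle, so $vu$ and $vu'$ project to distinct vertices. Hence $v$ projects to an edge, and the image of $xy$ is a straight turn. This proves (S2) when $e_2e_3$ is a subdivided edge. Otherwise $e_1e_2$ and $e_3e_4$ are subdivided edges, and $p(e_2e_3)$ is a subdivided edge $uv$. By what we have just seen, $u$ and $v$ both project to edges. These are distinct because $X$ has no 3-simplices, so $p(e_2e_3)$ is straight.

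In this case put $Y_n=\Sigma_n$ and $\sigma=\mathrm{id}$. Let $\Gamma$ be the union of the $Y_n$, with an edge added from each vertex $v\notin Y_0$ to $p(v)$, and let $\delta=d$. Then $\Gamma$ is locally finite and quasi-isometric to $G$, and (P1) and (P2) hold.

\section{Proof of the main result}\label{proof}

Write $\Gamma[a,b]$ for the subgraph spanned by the layers $Y_n$ with $a\le n\le b$. We will apply Theorem \ref{hurewicz} to the function equal to $n$ on $Y_n$.

\subsection{Finite presentations}

Given $K\ge1$ and $N\ge0$, define
\[
f:\Gamma[N,\infty]\to\Sigma_N/K,\qquad f=\pi p^{\,n-N}\sigma\ \text{ on }Y_n,
\]
collapsing the edges between layers, as (P1) allows.

\begin{lemma}\label{fmap}
\begin{enumerate}[label=\normalfont(\alph*)]
\item All supports of the restriction of $f$ to $\Gamma[N,N+k]$ have $\delta$-diameter at most $12K+6k+2$.
\item If $\alpha$ is a path in $\Gamma[N+K,\infty]$, or if $N=0$, then $\|f\alpha\|\le17\,\ell(\alpha)/K+8$.
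\end{enumerate}
\end{lemma}

\begin{proof}
By (P2), each point of $\sigma^{-1}(v)$ is within $\delta$-distance 3 of $\sigma^{-1}(v')$ if $v'$ is adjacent to $v$ or equal to $p(v)$. By repeated use of Lemma \ref{height}(c), vertices of $Y_N$ with the same image under $f$ are at $\delta$-distance at most $12K$. Each vertex of $\Gamma[N,N+k]$ is within $\delta$-distance $3k$ of a vertex of $Y_N$ with the same image. This gives (a). Part (b) follows from Proposition \ref{shortening}, or is trivial if $N=0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}(c)]
Since $R$ is finite, $d$ is at most a constant multiple of $\delta$. Given $r,k,n$, put $K=t=250r$ and $N=\max(0,n-r-K)$. Restrict $f$ to $A=\Gamma[n-r,n+k+r]$. By Lemma \ref{fmap}, paths of length at most $t$ in $A$ have $\|f\alpha\|\le25=t/(10r)$, and all supports have diameter $O(r+k)$. By Proposition \ref{criterion}, the vertex set of $\Gamma[n,n+k]$ has an $(r,O(r+k))$-coloring. Now apply Theorem \ref{hurewicz}.
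\end{proof}

In the rest of this section we may assume $C(6)$ or $C(4)$--$T(4)$. When $R$ is infinite, a $\delta$-bounded set need not be bounded, so further cuts are needed.

\subsection{Cutting a layer}

Let $n\ge1$. A \emph{branch} is a component of the graph obtained from $Y_n$ by deleting the bridges. It is a tree of $Y_n$ with parts of arcs attached. The \emph{depth} of one of its vertices is the distance to the root through the branch and the stem. Let $\rho:\Gamma_n\to\Gamma_{n-1}$ be the retraction that collapses each branch and its stem to the root, and sends the bridge of each cell to its base. In this subsection distances are measured in $\Gamma_n$, and no constant depends on $n$.

A word that is not a piece is a prefix of at most one relator. Since $S$ is finite, there is thus a nondecreasing function $\varphi$, with $\varphi(t)\ge t$, such that $|w|\le\varphi(t)$ whenever $w\in R$ has a nonempty prefix of length at most $2t+2$ that is not a piece.

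\begin{lemma}\label{proper}
\begin{enumerate}[label=\normalfont(\alph*)]
\item For each $M$ there is $M'\ge1$ such that, within distance $M$ of $\Gamma_{n-1}$, the map $\rho$ moves vertices by at most $M'$ and sends edges to paths of length at most $M'$.
\item Suppose that a reduced path of length at most $t$ in $Y_n$ crosses in succession the bridges of two cells $C,C'$, both longer than $\varphi(t)$. Then we are in the case $C(4)$--$T(4)$, and $CC'$ is a straight turn.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) Suppose that an end of a bridge has depth at most $t$. The corresponding side and the arc form a path of length at most $2t+2$. By the small cancellation condition it is not a piece, so the cell has length at most $\varphi(t)$. Thus every neighbor in $Y_n$ of a vertex of depth at most $t$ has depth at most $\varphi(t)+1$. The claim follows by induction on $M$.

(b) Bridges lie in the middle of their arcs, so both arcs have length at most $2t+2$. Under $C(6)$ this is impossible, as arcs are not pieces. In the other case, suppose that the base of $C$ is an initial segment of that of $C'$. Let $u$ be the valley of our path between the two bridges. The path from $u$ down to the root and along the base of $C$ is a piece, and so is the other side of $C$. The rest of $C$ runs from $u$ to the far end of the arc. It has length at most $2t+2$, and by $C(4)$ it is not a piece. This contradicts $\ell(C)>\varphi(t)$. The same argument applies with $C$ and $C'$ exchanged.
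\end{proof}

The point of the next lemma is that the number 20 does not depend on $t$.

\begin{lemma}\label{cut}
For each integer $t\ge1$ there is $M$ such that each $Y_n$, $n\ge1$, contains a set $Z$ of edges with the following properties.
\begin{enumerate}[label=\normalfont(\alph*)]
\item A reduced path of length at most $t$ in $\Gamma_n$ crosses $Z$ at most 20 times.
\item Each component of $\Gamma_n\smallsetminus Z$ has diameter at most $M$ or lies within distance $M$ of $\Gamma_{n-1}$.
\end{enumerate}
\end{lemma}

\begin{proof}
Under $C(4)$--$T(4)$ the bridges are the edges of $\Sigma_n$. An \emph{exit} is then an endpoint of a flat bridge lying over the end where $\theta$ is larger. Under $C(6)$, we regard no bridge as flat, and there are no exits. A \emph{milestone} is an edge of a branch whose deeper end has depth divisible by $t$. Let $Z_0$ consist of
\begin{itemize}
\item the bridges that are not flat, and those that are $t$-markers;
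\item the milestones whose distance, within their branch, from every exit is greater than $t$.
\end{itemize}
Put $E=100t^2$. Let $Z$ consist of the edges of $Z_0$ at distance greater than $\varphi(E)+2t$ from $\Gamma_{n-1}$. Call a path \emph{remote} if it is reduced, has length at most $E$, and stays at distance greater than $\varphi(E)$ from $\Gamma_{n-1}$. By Lemma \ref{proper}(b), a remote path contains at most one bridge under $C(6)$, and its bridges form a straight path in $\Sigma_n$ under $C(4)$--$T(4)$.

(a) A reduced path of length at most $t$ that crosses $Z$ is remote. Call its bridges \emph{inner}, except for the first two and the last two. Inner bridges are flat, and along them $\theta$ first falls and then rises. So at most two of them lie in $Z_0$. The bridges divide the path into segments lying in branches. With at most one exception, a segment between two inner bridges has an exit as an endpoint, and so avoids $Z_0$. This leaves at most seven segments. Each descends and then ascends, so it contains at most two milestones. The total is at most $4+2+14=20$.

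(b) We claim that a reduced path of length $E$, at distance greater than $\varphi(E)+2t$ from $\Gamma_{n-1}$, must cross $Z_0$. Suppose not. Its bridges are flat and are not $t$-markers, so by Lemma \ref{height}(b) there are at most $2t$ of them. Hence the path has a subpath of length $7t$ inside one branch. There is a milestone among the first $2t$ edges of this subpath, and another among the last $2t$. Each is within distance $t$ of an exit in the branch. These two exits are distinct and at most $9t$ apart. The path between them, extended by their two flat bridges, is remote. It gives a straight flat turn along which $\theta$ rises and then falls, contradicting Lemma \ref{height}(b).

By the claim, a component of $\Gamma_n\smallsetminus Z$ with a vertex at distance greater than $\varphi(E)+2t+E$ from $\Gamma_{n-1}$ has diameter at most $2E$.
\end{proof}

\subsection{The upper bound}

We now modify $f$ so that the supports of edges become bounded in the word metric.

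\begin{proposition}\label{modify}
For each $k\ge0$ there is an integer $c=c(k)\ge1$ with the following property. For all $K,t\ge1$ there is $D$ such that, for every $N\ge0$, some map of graphs $g:\Gamma[N,N+k]\to Q$ satisfies these conditions.
\begin{enumerate}[label=\normalfont(\alph*)]
\item Supports of edges have $d$-diameter at most $D$. Supports of vertices have $\delta$-diameter at most $D$, and $d$-diameter at most $D$ if $N=0$.
\item Every path $\alpha$ of length at most $t$ has non-overlapping subpaths $\beta_i$, at most $c$ in number, with $\|g\alpha\|\le c+\sum_i\|f\beta_i\|$.
\end{enumerate}
\end{proposition}

\begin{proof}
For $k=0$ take $g=f$ and $c=1$. The support of an edge consists of the ends of one marked edge, and Lemma \ref{fmap}(a) handles vertices.

Let $k\ge1$ and $n=N+k$. Take $Z\subseteq Y_n$ and $M$ from Lemma \ref{cut}, and an integer $M'$ from Lemma \ref{proper}(a). Let $g':\Gamma[N,n-1]\to Q'$ be given by induction, with $M't$ in place of $t$, and put $c'=c(k-1)$. Call a component of $\Gamma_n\smallsetminus Z$ \emph{low} if it lies within distance $M$ of $\Gamma_{n-1}$, and \emph{high} otherwise. The component containing $\Gamma_{n-1}$ is low.

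On the part of $\Gamma[N,n]$ lying in low components, put $g=g'\rho$. Send each high component to a new vertex. Send each edge of $Z$ to a new edge joining the images of its ends. This defines $Q\supseteq Q'$ and $g$. New vertices and edges have supports of $d$-diameter at most $M+2$. The support of an old vertex or edge lies within distance $2M'+1$ of its support under $g'$. This proves (a).

For (b) we may assume that $\alpha$ is reduced, because non-overlapping subpaths of its reduction are homotopic to non-overlapping subpaths of $\alpha$. Deleting the edges of $Z$ leaves at most 21 subpaths. Those in high components have constant image. Let $\alpha'$ be one in a low component. Since $\ell(\rho\alpha')\le M't$, there are at most $c'$ non-overlapping subpaths $\beta_i'$ of $\rho\alpha'$ with
\[
\|g\alpha'\|\le c'+\sum_i\|f\beta'_i\|.
\]
Each $\beta_i'$ is the image of a subpath $\beta_i$ of $\alpha'$, possibly trivial, with at most part of the image of an edge added at each end. The $\beta_i$ do not overlap.

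The maps $\sigma\rho$ and $p\sigma$ from $Y_n$ to $\Sigma_{n-1}$ agree on the trees. Both send an arc onto the $\sigma$-image of its base, a path of length at most two. So $f\rho$ sends edges to paths of length at most two, and $\|f\rho\beta\|\le\|f\beta\|+4$ for every path $\beta$. It follows that $\|f\beta_i'\|\le\|f\beta_i\|+8$. Thus (b) holds with $c=20+21\cdot9c'$.
\end{proof}

\begin{corollary}\label{balls}
For all integers $j,r\ge1$ there is $D$ such that every subset of $G$ of $\delta$-diameter at most $j$ has an $(r,D)$-coloring in the word metric.
\end{corollary}

\begin{proof}
A translate of the subset lies in $\Gamma_j$. Apply Proposition \ref{modify} with $N=0$, $K=1$, $k=j+r$ and $t=10r\,c(k)$. Here $f$ is constant, so $\|g\alpha\|\le t/(10r)$ whenever $\ell(\alpha)\le t$. All supports are uniformly $d$-bounded. Proposition \ref{criterion} now colors the vertices of $\Gamma_j$.
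\end{proof}

\begin{proof}[Proof of Theorem \ref{main}(a)]
Fix $r,k\ge1$, and choose in this order
\[
K=340r,\qquad k'=K+k+2r,\qquad c=c(k'),\qquad t=180rc.
\]
Given $n$, put $N=\max(0,n-r-K)$. Take $g:\Gamma[N,N+k']\to Q$ from Proposition \ref{modify}, and restrict it to $A=\Gamma[n-r,n+k+r]$. By Lemma \ref{fmap}(b), a path $\alpha$ of length at most $t$ in $A$ satisfies
\[
\|g\alpha\|\le c+\frac{17t}{K}+8c=\frac{t}{10r}.
\]
The $t$-neighborhoods of supports of edges have bounded $d$-diameter, and those of vertices have bounded $\delta$-diameter. The bounds do not depend on $n$. By Corollary \ref{balls}, both hypotheses of Proposition \ref{criterion} hold with constants depending only on $r$ and $k$. So the vertex set of $\Gamma[n,n+k]$ has an $(r,D(r,k))$-coloring, and Theorem \ref{hurewicz} gives $\asdim(G)\le2$.
\end{proof}

\subsection{The lower bound}

A finitely presented group has asymptotic dimension at most one exactly when it is virtually free \cite{FW,Gentimis}. Theorem \ref{main}(b) thus follows from part (a) and the next proposition. As in those papers, the starting point is that short cycles vanish in a one-dimensional nerve.

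\begin{proposition}
If $\asdim(G)\le1$, then up to shifts and inversion $R$ has at most $|S|$ elements.
\end{proposition}

\begin{proof}
The complement of the bridges is a spanning tree of $\Gamma$. Each cell contains its own bridge, and otherwise only bridges of lower level. So the cells, with chosen orientations, form a basis for the integral 1-cycles of $\Gamma$.

Let $w_1,\dots,w_k\in R$ be inequivalent under shifts and inversion. Let $C_i$ be the oriented cell reading $w_i$ from $1$, and let $r=\max|w_i|$. Take an $(r,D)$-coloring of $G$, and partition $G$ into the classes connected by monochromatic $r$-chains. Each translate $gC_j$ meets at most two classes. Choose a point in each class, and write $b(x)$ for the point chosen in the class of $x$. Choose geodesic 1-chains $[x,y]$ with $[y,x]=-[x,y]$. For an oriented edge $e$ from $x$ to $y$, consider the cycle
\[
z(e)=e+[y,b(y)]-[b(x),b(y)]-[x,b(x)].
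\]
Extend $z$ linearly to 1-chains. Since $b$ takes at most two values on $gC_j$, we have $z(gC_j)=gC_j$.

Let $u_i(e)$ be the coefficient of $C_i$ in $z(e)$. The cycles $x^{-1}z(e)$ come from closed paths of bounded length at $1$, so there are finitely many of them. As cells have finite stabilizers, the cochain $u_i$ has finite support. For $s\in S$, let $U_i(s)$ be the sum of $u_i$ over all edges labeled $s$, and extend $U_i$ to a homomorphism from the free group on $S$ to $\mathbb Z$. Then
\[
U_i(w_j)=\sum_{g\in G}u_i(gC_j)=
\begin{cases}|\operatorname{Stab}(C_i)|&\text{if }i=j,\\0&\text{otherwise.}\end{cases}
\]
Here no element reverses $C_i$, since $w_i$ is not conjugate to its inverse in the free group. The $U_i$ are therefore linearly independent, and $k\le|S|$.
\end{proof}

\section{Failure of linear control}\label{sharp}

We prove Theorem \ref{examples} by placing rescaled copies of all finite graphs in one group, with uniformly bounded distortion.

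\subsection{A cone of polygons}

Fix $m\ge6$ and a rational number $0<\mu<1$. Assume that $m=6$ or $\mu<1/m$. Given a finite connected simplicial graph $\Lambda$ with at least one edge, we build a complex $X$ of $m$-gons in $n$ steps. Edges added at step $j$ have length $\mu^j$, as in Floyd's rescaling \cite{Floyd}.

At step 1, take a vertex $o$ and an edge $ov_1$ for each vertex $v\in\Lambda$. For each edge $vw$ of $\Lambda$, attach an $m$-gon along $v_1ow_1$. The rest of its boundary is the first \emph{rim} over $vw$.

At step $j+1$, attach a new edge $v_jv_{j+1}$ at each $v_j$. Also attach a new edge at each interior vertex of a rim that has degree two. Call all these edges \emph{spokes}. Consecutive spokes along a rim are one or two edges apart. For each such pair, attach an $m$-gon along the two spokes and the part of the rim between them. The remaining boundary paths, which have $m-3$ or $m-4\ge2$ edges, form the new rims.

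The complex $X$ is simply connected, and two of its polygons share at most one edge. It is a union of isomorphic \emph{sectors}, one for each edge of $\Lambda$, glued along the \emph{spines} $ov_1\cdots v_n$. Let $\ell_j$ be the number of edges in a rim at step $j$. Always $\ell_j\le m^j$. If $m=6$, step $j$ adds $j^2$ polygons to each sector and $\ell_j=2j(j+1)$. Indeed, the next step then adds $\ell_j-(j^2-1)=(j+1)^2$ polygons, and $\ell_{j+1}=4(j+1)^2-\ell_j$. Under either of our assumptions, $\ell_n\mu^n\to0$.

\begin{lemma}\label{cone}
If $n$ is large, there are $i\le n$ and $a>0$ such that the weighted path metric on the 1-skeleton of $X$ satisfies $a\,d_\Lambda(v,w)\le d(v_i,w_i)\le2a\,d_\Lambda(v,w)$ for all vertices $v,w\in\Lambda$.
\end{lemma}

\begin{proof}
Let $a$ be the least length of a path in a sector that joins its two spines and avoids $o$. Say it runs from $v_i$ to $w_j$. It crosses a spoke between any two successive rims from the $i$th to the $j$th, so the spine segment from $w_j$ to $w_i$ has length at most $a$. Thus $d(v_i,w_i)\le2a$. The same holds in every sector, which gives the upper bound.

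For arbitrary $v,w$, a path from $v_i$ to $w_i$ that avoids $o$ crosses at least $d_\Lambda(v,w)$ sectors. A path through $o$ has length at least $2\mu$. Since $a\le\ell_n\mu^n$, this exceeds $a\operatorname{diam}(\Lambda)$ when $n$ is large.
\end{proof}

\subsection{Construction of the groups}

We use the following result of graphical small cancellation theory, due to Ollivier and, in this generality, to Gruber; see \cite{Ollivier} and \cite[Section 2]{GS}. Let $\Theta$ be a folded labeled graph. Suppose that whenever the label of a subpath of a simple closed path $\gamma$ also labels another path in $\Theta$, the subpath is shorter than $\ell(\gamma)/6$. Then each component of $\Theta$ embeds isometrically in the Cayley graph of the group whose relators are the labels of the closed paths in $\Theta$.

\begin{proof}[Proof of Theorem \ref{examples}]
For the first statement, take $m=6$ and $1/(6\lambda)<\mu<1$. For the second, take $\mu<1/m$. Enumerate the graphs $\Lambda$ up to isomorphism. For each, take $X$ and $n$ as in Lemma \ref{cone}. Choose $N$ so that $N\mu,\dots,N\mu^n$ are integers, all at least 36. For the first statement, require also that
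\begin{equation}\label{ratio}
\frac1{6\mu}+\frac1{N\mu^n}<\lambda .
\end{equation}
Then choose a large integer $k$, different for different $\Lambda$.

We use four letters $x,y,z,s$. Replace each vertex of $X$ by a path labeled $s^k$, and attach the incident edges at distinct vertices of this path. Replace each edge of length $\mu^j$ by a \emph{long edge}: a path labeled by a product of $N\mu^j$ blocks $zu$, where $u$ is a positive word of length $k$ in $x,y$. As $k$ is large, all these blocks can be chosen distinct. Let $\Theta$ be the disjoint union of the resulting graphs. It is folded. Let $G$ be the group it defines.

Consider a component with parameter $k$. A reduced path in it of length at least $6(k+1)$ contains a subpath labeled $(zuz)^{\pm1}$. It is therefore the only path in $\Theta$ with its label. Simple closed paths in the component have length at least $36(k+1)$. So the components of $\Theta$ embed isometrically in the Cayley graph of $G$.

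Since each $X$ is simply connected, $G$ is presented by the labels of the polygons, which are cyclically reduced. Consider a piece of this classical presentation, read along a polygon with parameter $k$. Either it is shorter than $6(k+1)$, or the path reading it also lies on another polygon. In the latter case it meets the interior of at most one long edge. In both cases it contains the midpoint of at most one long edge, so $C(m)$ holds. If the polygon was added at step $j$, the piece is shorter than $(N\mu^{j-1}+6)(k+1)$, while the polygon has length at least $mN\mu^j(k+1)$. So \eqref{ratio} gives $C'(\lambda)$ in the first statement. By Theorem \ref{main}, $\asdim(G)=2$.

The paths $s^k$ lengthen a route through long edges by a factor of at most $19/18$. By Lemma \ref{cone}, for each $\Lambda$ there are thus a number $b=N(k+1)a\ge1$ and a map $\iota$ from its vertices to $G$ with
\[
b\,d_\Lambda(v,w)\le d(\iota v,\iota w)\le3b\,d_\Lambda(v,w).
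\]
Suppose that $\asdimAN(G)\le q$, with control function $Ar+B$. Pull back a coloring at scale $3b$ along $\iota$. This colors every $\Lambda$ with $q+1$ colors so that monochromatic paths have diameter at most $3A+B$. Now let $\Lambda$ be a large cube in $\mathbb Z^{q+1}$, with points adjacent when their $\ell^\infty$-distance is one. By the Hex theorem \cite{Gale}, some monochromatic path joins opposite faces. This is a contradiction.
\end{proof}

\begin{remark}\label{golberg}
The failure of small cancellation theory beyond $1/5$ goes back to Gol'berg \cite{Golberg}. Here is the form used in the introduction. Take a finite presentation of $\mathbb Z^q$ with cyclically reduced relators, and replace each generator by a product of five new letters. Subdivide each 2-cell, a $k$-gon, into two rings of $k$ pentagons around a central $k$-gon, in the pattern of a dodecahedron. Then identify all vertices. This presents the free product of $\mathbb Z^q$ and a free group. All pieces are single letters and all relators have length at least five, so the presentation satisfies $C'(\lambda)$ for every $\lambda>1/5$.
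\end{remark}

One borderline case is covered neither by Sledd's theorem nor by Theorem \ref{examples}.

\begin{question}
Suppose that $S$ is finite, $R$ is infinite, and every piece of a relator $w$ has length at most $|w|/6$, with equality allowed. Is $\asdimAN\langle S\mid R\rangle=2$?
\end{question}

\end{document}
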